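\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{informal}{Informal Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{remark}{Remark}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\obj}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Understanding Dominant Strategies:\\ When Mechanism Design Becomes Algorithm Design}
\author{Claude}
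\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a black-box reduction from revenue-optimal \emph{dominant-strategy} mechanism design to algorithm design. It applies to any number of independent bidders with \emph{arbitrary} types, under \emph{any} feasibility constraints that allow bidders to be turned away. From an $\alpha$-approximation algorithm for virtual welfare, it builds in quasi-polynomial time an exactly dominant-strategy truthful mechanism that earns a $(1-\epsilon)\alpha$ fraction of the revenue of the best such mechanism. Earlier reductions of this generality give only Bayesian truthfulness. To our knowledge, no subexponential approximation scheme was known under dominant strategies, even for additive bidders.

We also show where such reductions end. If the bidders are additive and i.i.d.\ except for \emph{one} correlated bidder, then beating $4/5$ of the optimal revenue takes exponentially many queries to the prior, and is \#P-hard when the prior is given by a circuit. For general objectives, exponentially many calls to an exact algorithm are needed even with i.i.d.\ bidders, and even if a polynomial factor may be lost.
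\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{mechanism} is an algorithm whose inputs come from agents who care about its output. How hard it is to design one depends on what we promise these agents. A \emph{Bayesian incentive compatible} (BIC) mechanism promises that honesty is best on average, provided that the agent shares the designer's prior and everyone else is honest. A \emph{dominant-strategy incentive compatible} (DSIC) mechanism promises that honesty is best whatever the others do.

For the weaker promise there is a general theory. Cai, Daskalakis and Weinberg~\cite{CDW13} reduced the design of optimal BIC mechanisms for independent bidders to a problem with no incentives. For revenue, that problem is to maximize \emph{virtual welfare}, a given linear combination of the bidders' possible valuations. With single-dimensional bidders, Myerson's classical reduction~\cite{Myerson81} delivers the stronger promise as well. This leads to our question:

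\begin{quote}
\emph{Does the design of optimal dominant-strategy mechanisms for multi-dimensional bidders also reduce to algorithm design?}
\end{quote}

The obstacle is one of size. BIC constrains only averages over a bidder's opponents, so polynomially many numbers capture all that matters about a mechanism. DSIC imposes separate constraints for every profile of opponents, and the natural linear program~\cite{DFK11} grows exponentially with the number of bidders. Nor can we solve the Bayesian problem and convert the answer, since the optimal DSIC revenue can be strictly smaller~\cite{Yao17}. We show that a reduction exists nevertheless. Throughout, $N$ is the sum over the bidders of their numbers of types.

\begin{informal}\label{inf:main}
Consider independent bidders with arbitrary types, and any feasibility constraints under which bidders can be excluded. Given black-box access to an $\alpha$-approximation algorithm for virtual welfare, one can compute an exactly DSIC, ex-post individually rational mechanism that earns a $(1-\epsilon)\alpha$ fraction of the optimal DSIC revenue. For constant $\alpha$ and $\epsilon$, the running time is $N^{O(\log N)}$ times a polynomial in the bit complexity of the input.
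\end{informal}

The formal statement is Theorem~\ref{thm:main} in Section~\ref{sec:revenue}. A few comments are in order.
\begin{enumerate}
\item The algorithmic problem is exactly the one used for revenue in~\cite{CDW13}. So we obtain quasi-polynomial approximation schemes for additive bidders, unit-demand bidders, and additive bidders under matroid constraints. A bidder's values may be arbitrarily correlated across items.
\item The loss is multiplicative, and values and probabilities may be exponentially spread out. Truthfulness holds at every profile, in expectation over the mechanism's lottery.
\item Exclusion means that a bidder can be given nothing without affecting the others. It is possible in combinatorial auctions, under downward-closed constraints, and for excludable public goods. The Bayesian reduction does not need it.
\item The running time is quasi-polynomial. We do not know whether it can be made polynomial for fixed $\epsilon$.
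\end{enumerate}

The proof starts from the optimal mechanism. We exclude each bidder with probability $\epsilon$ and let a sample from her distribution bid in her place. This keeps the mechanism DSIC and costs an $\epsilon$ fraction of the revenue. It also applies a noise operator to the menu that each bidder faces, so the menu is now close to a sum of terms that each depend on only logarithmically many opponents. We search over such sums by gradient descent. What we find is only nearly feasible, and only at most profiles. We repair both defects in a way that no bidder can influence through her own report.

\subsection{Correlated Bidders}

Resampling a bidder is harmless only if she is independent of the others. One might suspect that this is a weakness of the proof, since the DSIC constraints never mention the prior. It is not. We work in the oracle model of~\cite{RS02,DFK11}, where a mechanism may ask for conditional probabilities under the prior.

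\begin{informal}\label{inf:corr}
Consider additive bidders and one copy of each item, with no further constraints. Suppose that all bidders but one are i.i.d. Earning a $4/5+\epsilon$ fraction of the optimal DSIC revenue requires $2^{N^{\Omega(1)}}$ queries to the prior. If a circuit that answers the queries is given, the problem is \#P-hard.
\end{informal}

Virtual welfare is trivial to maximize here, one item at a time. The proof (Theorem~\ref{thm:corr}) makes the incentive constraints carry out the sum-check computation for a hidden polynomial. Each type learns one value of a univariate polynomial from the type before it, and competition for items makes different bidders agree on that polynomial. The optimal revenue then reveals whether an exponentially long sum is zero.

\subsection{General Objectives}

The reduction of~\cite{CDW13} goes beyond revenue. It handles any concave objective $\obj$ of the allocation, given an algorithm for $\obj$ plus virtual welfare. This part of the theory has no dominant-strategy counterpart (Theorem~\ref{thm:general}).

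\begin{informal}\label{inf:general}
There are linear objectives $\obj$ for i.i.d.\ additive bidders such that coming within a factor $N^{\Omega(1)}$ of the best DSIC mechanism requires $2^{N^{\Omega(1)}}$ calls to an exact algorithm for $\obj$ plus virtual welfare.
\end{informal}

\subsection{Related Work}

\paragraph{Revenue Maximization.} Reductions for BIC mechanisms were developed for additive bidders in~\cite{CDW12} and for arbitrary types in~\cite{CDW13}; see also~\cite{COVZ21}. Optimal DSIC mechanisms for additive or unit-demand bidders can be found in time polynomial in the number of \emph{profiles}~\cite{DFK11}. Approximation schemes are known under symmetry or hazard-rate assumptions~\cite{DW12,CH13}, and simple DSIC mechanisms give constant factors when the items are independent~\cite{Yao15,CZ17}. Recent work studies exact optimization with i.i.d.\ values~\cite{LLW26}, and closed forms for two bidders and two items~\cite{OM26}.

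\paragraph{Hardness.} For one item and correlated bidders, lookahead auctions approach a ratio of $e/(e+1)$ in polynomial time~\cite{Ronen01,DFK11,CHLW11}, and Dobzinski and Uziely~\cite{DU18} showed that this analysis is tight. Hardness is known for ascending~\cite{RS02} and for deterministic~\cite{PP11} auctions. Our bound uses many items, is exponential, and applies to all randomized mechanisms. The hardness results of~\cite{DFK11,CDW13} concern valuations for which virtual welfare is itself hard. The black-box impossibilities of~\cite{CIL12,GLT19} compare a mechanism with a given algorithm, whereas we compare it with the best truthful mechanism.

\paragraph{Techniques.} Approximating noise-stable functions by low-degree ones is standard in learning theory~\cite{LMN93,BOW10}. We also use barycentric spanners~\cite{AK08}, Gilbert's algorithm~\cite{Gilbert66} with an approximate oracle as in~\cite{KKL09}, and online gradient descent~\cite{Zinkevich03}. Scaling by $\alpha$ to make a fractional point implementable goes back to~\cite{LS11}. Mixing in a simple mechanism to absorb small errors appears in~\cite{HL10}. The lower bounds use cyclic monotonicity~\cite{Rochet87}, the sum-check recursion~\cite{LFKN92}, and the query complexity of summing a polynomial~\cite{JKRS09,AW09}. The device of letting low bids jointly encode the right price for a high bidder is from~\cite{DU18}.

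\subsection{Paper Structure}
Section~\ref{sec:prelim} sets up the model. Section~\ref{sec:revenue} gives the reduction, with two routine proofs left to Appendix~\ref{app:routine}. Section~\ref{sec:corr} treats correlated bidders, and Section~\ref{sec:general} treats general objectives.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Mechanism Design Setting.} There are $m$ bidders and a finite set $\cF$ of feasible outcomes. Bidder $i$ has a finite set $T_i$ of types, each a function from $\cF$ to $\mathbb{R}_+$. We write $N=\sum_i|T_i|$ and assume $N\ge2$. Bidders are quasi-linear and risk-neutral. The profile $t$ is drawn from a prior $\cD$, which is a product $\times_i\cD_i$ until Section~\ref{sec:corr}.

\begin{definition}[Excludability]
The setting is \emph{excludable} if from any $X\in\cF$ and $S\subseteq[m]$ we can compute an outcome $X^S\in\cF$ with the following property. For every $s\in T_i$, we have $s(X^S)=s(X)$ if $i\in S$, and $s(X^S)=0$ otherwise. We call $X^\emptyset$ the \emph{null outcome}.
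\end{definition}

\paragraph{Mechanisms.} A mechanism maps each reported profile in $\times_iT_i$ to a random outcome and random payments. It is \emph{DSIC} if, for all $i$, $t_i$ and $t_{-i}$, reporting $t_i$ maximizes the expected utility of type $t_i$. The expectation is over the mechanism's coins only. It is \emph{individually rational} (IR) if each payment always lies between $0$ and the bidder's reported value for the outcome. It is enough to ensure this in expectation over the coins, as we can then charge a fixed fraction of the reported value of the realized outcome.

\paragraph{Goal of the designer.} We write $\OPT$ for the largest expected revenue of a DSIC, IR mechanism. The designer wants a DSIC, IR mechanism whose revenue is close to $\OPT$.

\paragraph{The Algorithmic Problem.} An \emph{$\alpha$-approximation algorithm for virtual welfare} takes rational weights $w_i(s)$ of either sign. It returns an outcome $X$ for which $\sum_i\sum_{s\in T_i}w_i(s)s(X)$ is at least $\alpha$ times its maximum over $\cF$. This is the problem SADP of~\cite{CDW13} with two input functions. We take the algorithm to be deterministic.\footnote{A randomized algorithm is handled as in~\cite{CDW13}, by repeating it and fixing its coins in advance. Our mechanism stays DSIC and IR even if the approximation guarantee fails.}

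\paragraph{Representation Questions.} The distributions $\cD_i$ are listed explicitly. We let $b$ bound the bit complexity of $\alpha$, of the probabilities, and of the values $s(X)$. Evaluating a type, excluding bidders and calling the algorithm each count as one step. All norms are Euclidean.

\subsection{Implicit Menus}\label{sec:menus}

Fix an excludable setting and an $\alpha$-approximation algorithm $G$.

We first choose a unit of money. For $s\in T_i$, let $X_s$ be the output of $G$ when all weight is on $s$, and let $\Gamma=\max_{i,s}\cD_i(s)s(X_s)$. Offering $X_s^{\{i\}}$ to bidder $i$ at price $s(X_s)$ shows that $\OPT\ge\Gamma$. Also $\sum_{i,s}\cD_i(s)\max_Xs(X)\le N\Gamma/\alpha$. If $\Gamma=0$ there is nothing to do. Otherwise we divide all values by $N\Gamma/\alpha$, and get
\begin{equation}\label{eq:scale}
\sum_i\sum_{s\in T_i}\cD_i(s)\max_Xs(X)\le1,\qquad \OPT\ge\alpha/N.
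\end{equation}

Following~\cite{CDW13}, we describe an outcome only through the values that types have for it. We need well-conditioned coordinates for these values. Let $C=2/\alpha$.

\begin{lemma}\label{lem:spanner}
In time $\poly(N,b)$ we can find, for each bidder $i$, outcomes $B_{i1},\dots,B_{ir_i}$ with the following properties. They exclude all other bidders, and their value vectors $(s(B_{il}))_{s\in T_i}$ are linearly independent. Every $X\in\cF$ has coefficients $\pi_i(X)\in[-C,C]^{r_i}$ with $s(X)=\sum_l\pi_{il}(X)s(B_{il})$ for all $s\in T_i$.
\end{lemma}

For $y\in\mathbb{R}^{r_i}$ and $s\in T_i$, write $s(y)=\sum_ly_ls(B_{il})$. Let $\pi(X)=(\pi_i(X))_i$, extend $\pi$ to lotteries by taking expectations, and let $P$ be the convex hull of $\pi(\cF)$. Points of $P$ have at most $N$ coordinates. By excludability, $P$ is closed under setting any bidder's block to zero, and $\pi(B_{il})$ is a standard unit vector. Every linear function of $\pi(X)$ is a virtual welfare, so $G$ approximately maximizes linear functions over $P$.

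\begin{definition}[Implicit Menu]
An \emph{implicit menu} for bidder $i$ is a vector $u_i=((y_i(s))_{s\in T_i},\rho_i)$ with $y_i(s)\in\mathbb{R}^{r_i}$ and $\rho_i\in\mathbb{R}$. It is \emph{truthful} if $y_i(s)\in[-C,C]^{r_i}$, $\rho_i\in[0,1]$, and there are prices $p(s)\ge0$ such that
\[
s(y_i(s))-p(s)\ge\max\{0,\;s(y_i(s'))-p(s')\}\quad\text{for all }s,s'\in T_i,
\qquad \rho_i\le\sum_s\cD_i(s)p(s).
\]
The truthful menus form a polytope $K_i$ that contains the origin.
\end{definition}

A tuple $U=(u_1,\dots,u_m)$ of menus has at most $2N^2$ coordinates. Let $\rho(U)=\sum_i\rho_i$, and let $Y_t(U)=(y_i(t_i))_i$ be what the profile $t$ orders from these menus. A \emph{menu system} is a map $t\mapsto U(t)=(u_i(t_{-i}))_i$, in which no bidder's menu depends on her own type.

The optimal mechanism gives a menu system $U^0$. Here $y_i(s)$ is $\pi_i$ of the lottery chosen at $(s,t_{-i})$, and $\rho_i$ is bidder $i$'s expected payment given $t_{-i}$. All its menus are truthful and $Y_t(U^0(t))\in P$. Moreover $\E_{\cD}[\rho(U^0(t))]=\OPT$, and $\rho(U^0(t))\le1$ by~\eqref{eq:scale}.

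\section{Revenue Maximization}\label{sec:revenue}

The plan is as follows. In Section~\ref{sec:tables} we show that some nearly optimal menu system is close to one with a short description. In Section~\ref{sec:repair} we turn \emph{any} short description into an exactly DSIC mechanism. In Section~\ref{sec:train} we find a description whose mechanism earns enough.

Fix $\epsilon\in(0,1)$ and let $M=N/(\alpha\epsilon)$. We use the parameters
\[
\gamma=\frac{\epsilon\alpha^2}{N},\qquad \tau=\frac{\gamma}{N^2},\qquad \delta=\frac{\gamma}{4N},\qquad \Lambda=\frac{N^2}{\tau},\qquad H=\frac{2(\Lambda+1)}{\delta}.
\]
These numbers and their inverses are at most $\poly(M)$. We also set
\[
d=\left\lceil\frac1\epsilon\ln\frac{2NCH}{\gamma}\right\rceil=O\!\left(\frac{\log M}{\epsilon}\right),\qquad \Phi=(N+1)^d.
\]

Rare types must be served correctly too, so we measure errors under a distribution that has none. Let $\mu_i$ be $\cD_i$ with probability $1-\tau$ and uniform on $T_i$ otherwise, and let $\mu=\times_i\mu_i$. Then $\mu_i(s)\ge\tau/N$ for all $s$. The total variation distance between $\mu$ and $\cD$ is at most $m\tau$. Hence any functions $f_i$ with values in $[0,1]$ satisfy
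\begin{equation}\label{eq:tv}
\Big|\,\E_\mu\sum_if_i(t_{-i})-\E_\cD\sum_if_i(t_{-i})\Big|\le m^2\tau\le\gamma.
\end{equation}
The polytope $K_i$ is still defined using the true distribution $\cD_i$.

\subsection{Low-Degree Menus}\label{sec:tables}

Call a tuple $U$ \emph{admissible at $t$} if all its menus are truthful, $Y_t(U)\in\alpha P$, and $\rho(U)\le1$.

\begin{definition}[Table]
A \emph{table} $\theta$ contains an implicit menu $\theta(i,S,t_S)$ for every bidder $i$, every set $S$ of at most $d$ other bidders, and every assignment $t_S$ of types to them. It defines the menu system $V^\theta$ with
\[
v_i^\theta(t_{-i})=\sum_S\theta(i,S,t_S).
\]
\end{definition}

A table has at most $\Phi$ entries per bidder. Its menus need not be truthful.

\begin{proposition}\label{prop:lowdegree}
There are a menu system $U^*$ and a table $\theta^*$ such that:
\begin{enumerate}
\item $U^*(t)$ is admissible at $t$ for every profile $t$;
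\item $\E_\mu[\rho(U^*(t))]\ge\alpha(1-\epsilon)(\OPT-\gamma)$;
\item $\E_\mu\|U^*(t)-V^{\theta^*}(t)\|\le\gamma/H$ and $\|\theta^*\|^2\le2N^2\Phi\,4^dC^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $t$, \emph{keep} each bidder independently with probability $1-\epsilon$. Obtain $\tilde t$ by replacing the type of each bidder $j$ who is not kept with a fresh sample from $\mu_j$. Define
\[
u_i^*(t_{-i})=\alpha(1-\epsilon)\,\E[u_i^0(\tilde t_{-i})].
\]
This menu is truthful because $K_i$ is convex and contains the origin. Also $\rho(U^*(t))=\alpha(1-\epsilon)\E[\rho(U^0(\tilde t))]\le1$.

Now take $Y_{\tilde t}(U^0(\tilde t))\in P$ and set to zero the blocks of the bidders who are not kept. The result lies in $P$. Whether $i$ is kept is independent of $\tilde t_{-i}$, and if she is kept then $\tilde t_i=t_i$. So the expectation of this random point is $Y_t(U^*(t))/\alpha$, which proves part~1. If $t\sim\mu$ then $\tilde t\sim\mu$, so~\eqref{eq:tv} gives part~2.

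For part~3, let $f(t_{-i})$ be one coordinate of $u_i^0$, so that $|f|\le C$. We use the Efron--Stein decomposition~\cite[Chapter~8]{ODonnell14}:
\[
f=\sum_Sf^{=S},\qquad f^{=S}(t_S)=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,\E_\mu[f\mid t_{S'}].
\]
The terms are orthogonal under $\mu$, and $|f^{=S}|\le2^{|S|}C$. The term $f^{=S}$ has mean zero in each of its variables, so resampling multiplies it by $(1-\epsilon)^{|S|}$ in expectation. The corresponding coordinate of $u_i^*$ is therefore $\alpha\sum_S(1-\epsilon)^{|S|+1}f^{=S}$.

Let $\theta^*$ list the terms with $|S|\le d$. The bound on $\|\theta^*\|$ follows. By orthogonality, the omitted terms have $L^2(\mu)$ norm at most $Ce^{-\epsilon d}$. Summing over coordinates gives $\E_\mu\|U^*-V^{\theta^*}\|\le2NCe^{-\epsilon d}\le\gamma/H$.
\end{proof}

\subsection{From Tables to Mechanisms}\label{sec:repair}

We use $G$ to check a tuple of menus at a single profile. For a tuple $V$, let $\hat V$ be obtained by projecting each $v_i$ onto $K_i$.

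\begin{lemma}\label{lem:test}
There is a deterministic test that takes a profile $t$ and a rational tuple $V$, runs in time polynomial in $M$, $b$ and the bit complexity of $V$, and does one of the following.
\begin{enumerate}
\item It \emph{accepts}. Then $\|\hat V-V\|\le\delta$, and it returns a lottery $Z$ over $\cF$ with $\|\pi(Z)-Y_t(V)\|\le\delta$.
\item It \emph{rejects}. Then it returns a vector $g$ with $\|g\|\le1/\delta$ such that $g\cdot(U-V)\ge1/2$ for every $U$ admissible at $t$.
\end{enumerate}
\end{lemma}

Fix a table $\theta$. Call a profile $t$ \emph{bad} if the test rejects $(t,V^\theta(t))$. Call bidder $i$ \emph{live} at $t$ if none of the profiles $(s,t_{-i})$, $s\in T_i$, is bad. Write $(\hat y_i,\hat\rho_i)$ for the projection of $v_i^\theta(t_{-i})$ onto $K_i$. Let $\hat p_i$ be prices that witness its truthfulness, chosen by a fixed rule. Bidder $i$'s projected menu, her prices, and whether she is live all depend on $t_{-i}$ alone.

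\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
On reported profile $t$, compute the set $S$ of live bidders. If $S\ne\emptyset$, then $t$ is not bad; let $Z$ be the lottery returned by the test at $t$. Otherwise let $Z$ be the null outcome.
\begin{itemize}
\item With probability $1-\epsilon$, draw $X$ from $Z$ and choose $X^S$.
\item For each $i$ and $l$, choose $B_{il}$ with probability
\[
\beta_{il}=\frac{\epsilon}{2N}+(1-\epsilon)\,\one[i\in S]\,\big(\hat y_{il}(t_i)-\pi_{il}(Z)\big).
\]
\item With the remaining probability, choose the null outcome.
\end{itemize}
Charge bidder $i$ the amount $(1-\epsilon)\,\one[i\in S]\,\hat p_i(t_i)$ in expectation.
\end{minipage}}
\caption{The mechanism defined by a table $\theta$.}
\label{fig:mech}
\end{figure}

To measure the revenue of the mechanism in Figure~\ref{fig:mech}, define
\[
\score_\theta(t)=\rho(\hat V^\theta(t))-\Lambda\cdot\one[t\text{ is bad}].
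\]

\begin{proposition}\label{prop:repair}
For every table $\theta$, the mechanism of Figure~\ref{fig:mech} is well defined, DSIC and IR. Its expected revenue under $\cD$ is at least $(1-\epsilon)(\E_\mu[\score_\theta(t)]-\gamma)$.
\end{proposition}

\begin{proof}
If $i$ is live then $|\hat y_{il}(t_i)-\pi_{il}(Z)|\le2\delta\le\epsilon/(2N)$. So every $\beta_{il}$ lies in $[0,\epsilon/N]$, and their sum is at most $\epsilon$. The mechanism is thus well defined.

The terms involving $Z$ cancel in the expected value of $\pi_i$ at the chosen outcome, which is exactly
\[
(1-\epsilon)\,\one[i\text{ is live}]\,\hat y_i(t_i)+\frac{\epsilon}{2N}(1,\dots,1).
\]
So for fixed $t_{-i}$, bidder $i$ faces a scaled copy of a truthful menu, together with a gift that does not depend on her report. The gift has nonnegative value to every type. This proves DSIC and IR.

By independence, the revenue is at least $(1-\epsilon)\E_\cD\sum_i\one[i\text{ is live}]\hat\rho_i$. By~\eqref{eq:tv}, replacing $\cD$ with $\mu$ changes the expectation by at most $\gamma$. If $i$ is not live, then a draw of $t_i$ from $\mu_i$ gives a bad profile with probability at least $\tau/N$. Hence
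\[
\sum_i\Pr_\mu[i\text{ is not live}]\le\frac{mN}{\tau}\Pr_\mu[t\text{ is bad}]\le\Lambda\Pr_\mu[t\text{ is bad}].
\]
The revenue bound follows because $\hat\rho_i\le1$.
\end{proof}

\subsection{Finding a Good Table}\label{sec:train}

The score is not concave in $\theta$, but the test supplies a substitute for its gradient. Given $\theta$ and $t$, let $V=V^\theta(t)$. If the test accepts, let $h$ be the gradient of the linear function $\rho$. If it rejects with vector $g$, let $h=2(\Lambda+1)g$. In both cases $\|h\|\le H$.

\begin{observation}\label{obs:gradient}
For every $U$ admissible at $t$, we have $\rho(U)-\score_\theta(t)\le h\cdot(U-V)+\gamma$.
\end{observation}

\begin{proof}
If the test accepts, then $h\cdot(U-V)=\rho(U)-\rho(V)$, and $\rho(V)\le\rho(\hat V)+N\delta\le\score_\theta(t)+\gamma$. If it rejects, then $h\cdot(U-V)\ge\Lambda+1$, while $\rho(U)\le1$ and $\score_\theta(t)\ge-\Lambda$.
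\end{proof}

\paragraph{The Algorithm.} Let $\eta=\gamma/(\Phi H^2)$ and $J=\lceil2N^2\Phi\,4^dC^2/(\eta\gamma)\rceil$. Start from the zero table $\theta_1$. For $j=1,\dots,J$:
\begin{enumerate}
\item Draw $t^j$ from $\mu$, and compute the vector $h^j=(h_i^j)_i$ above for $\theta_j$ and $t^j$.
\item Obtain $\theta_{j+1}$ by adding $\eta h_i^j$ to the entry $(i,S,t^j_S)$ of $\theta_j$, for all $i$ and $S$.
\end{enumerate}
Output the mechanism defined by $\theta_j$, for $j$ uniformly random in $[J]$.

To keep the numbers short, we round the coordinates of $h^j$ toward zero to $\poly(M)$ binary digits. All tables have entries of magnitude at most $J\eta H\le2^{\poly(M)}$. So with enough digits, Observation~\ref{obs:gradient} holds for the rounded vector with $2\gamma$ in place of $\gamma$.

\begin{theorem}\label{thm:main}
Consider an excludable setting with independent bidders. Let $G$ be an $\alpha$-approximation algorithm for virtual welfare, let $\epsilon\in(0,1)$, and let $M=N/(\alpha\epsilon)$. The algorithm above runs in time
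\[
\poly(b)\cdot M^{O(\epsilon^{-1}\log M)}
\]
and calls $G$ on inputs of size $\poly(b,M)$. It always outputs a DSIC, IR mechanism, which can be executed within the same time bound. The expected revenue, over the prior and the algorithm's coins, is at least $(1-8\epsilon)\alpha\cdot\OPT$.
\end{theorem}

\begin{proof}
The time bounds follow from Lemmas~\ref{lem:spanner} and~\ref{lem:test}, since $\Phi$ and $J$ are $M^{O(d)}$. Executing the mechanism takes $N$ runs of the test. It is DSIC and IR by Proposition~\ref{prop:repair}.

Write $V^j=V^{\theta_j}(t^j)$. An update adds $\eta h_i^j$ to at most $\Phi$ entries of bidder $i$, and these are exactly the entries summed at $t^j$. Therefore
\[
\|\theta_{j+1}-\theta^*\|^2\le\|\theta_j-\theta^*\|^2-2\eta\,h^j\cdot\big(V^{\theta^*}(t^j)-V^j\big)+\eta^2\Phi H^2.
\]
Summing over $j$ gives
\[
\frac1J\sum_jh^j\cdot\big(V^{\theta^*}(t^j)-V^j\big)\le\frac{\|\theta^*\|^2}{2\eta J}+\frac{\eta\Phi H^2}{2}\le\gamma.
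\]
By part~3 of Proposition~\ref{prop:lowdegree}, replacing $V^{\theta^*}(t^j)$ with $U^*(t^j)$ raises the expectation of the left side by at most $\gamma$. Now apply Observation~\ref{obs:gradient} with $U=U^*(t^j)$. Since $t^j$ is independent of $\theta_j$,
\[
\frac1J\sum_j\E\,\E_\mu[\score_{\theta_j}(t)]\ge\E_\mu[\rho(U^*(t))]-4\gamma\ge\alpha(1-\epsilon)\OPT-5\gamma.
\]
By Proposition~\ref{prop:repair}, the expected revenue is at least $(1-\epsilon)^2\alpha\OPT-6\gamma$. Finally, $\gamma\le\epsilon\alpha\OPT$ by~\eqref{eq:scale}.
\end{proof}

When types are additive over bidder--item pairs, virtual welfare maximization is the problem of finding a feasible set of maximum weight. Unit-demand bidders are the case where the feasible sets are matchings.

\begin{corollary}
Optimal DSIC revenue has a quasi-polynomial-time approximation scheme for independent additive bidders, for independent unit-demand bidders, and for independent additive bidders whose feasible allocations form a matroid or an intersection of two matroids.
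\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} also holds for any nonnegative combination of revenue and the bidders' total utility, and in particular for consumer surplus. Scale the larger coefficient to $1$, and in the definition of $K_i$ bound $\rho_i$ by this combination. Then~\eqref{eq:scale} still holds, as $X_s^{\{i\}}$ can be either sold or given away. The gift only increases the objective.
\end{remark}

\section{Correlated Bidders}\label{sec:corr}

In this section bidders are additive, and an outcome gives each item to at most one bidder. The type spaces are known. A \emph{query} specifies types for any subset of the bidders and returns their joint probability under the prior. Two queries give any conditional probability. An \emph{oracle mechanism} is a randomized algorithm that receives a reported profile, makes queries, and outputs an allocation and payments. It must be DSIC and IR for every prior.

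In Section~\ref{sec:types} we build a population of i.i.d.\ \emph{weak} bidders, who all value one item, the \emph{prize}, at about $1$. A hidden polynomial singles out a few of them as \emph{eligible}. In Section~\ref{sec:yield} we show that a DSIC mechanism can steer the prize to eligible bidders if the polynomial has a nonzero sum, and essentially cannot otherwise. In Section~\ref{sec:strong} we add one correlated bidder who turns this difference into revenue.

\subsection{The Type Space}\label{sec:types}

Fix $\epsilon\le1/10$ such that $W=1/\epsilon$ is an integer. Fix also an integer $L\ge1$ and an odd prime $p$. Let $g\in\Fp[x_1,\dots,x_L]$ have degree at most two in each variable. Define
\[
g_0=g,\qquad g_a=g_{a-1}|_{x_a=0}+g_{a-1}|_{x_a=1}\quad(1\le a\le L).
\]
Then $g_L$ is the constant $\Sigma(g)=\sum_{x\in\{0,1\}^L}g(x)$. We view each $g_a$ as a function on $\Fp^{L+1}$ that ignores the last coordinate. The items and types below do not depend on $g$.

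\paragraph{Labels.} Besides the prize, there is a \emph{wire item} $[a,\xi,\sigma]$ for all $0\le a\le L$ and $\xi,\sigma\in\Fp$. We call $a$ its \emph{layer}. A \emph{slot} is one of the following:
\begin{itemize}
\item a triple $(a,\xi',q)$, where $a\in[L]$, $\xi'\in\Fp$, and $q$ is a univariate polynomial of degree at most two;
\item a pair $(L+1,I)$, where $I$ is a wire item of layer $0$.
\end{itemize}
The first entry of a slot is its layer. We identify the set $\cB$ of slots with a cyclic group, in any way. The set $\cL$ of \emph{labels} has two kinds of elements, and each label \emph{wants} a few items.
\begin{itemize}
\item A \emph{gate label} is a pair $(\beta,\xi)\in\cB\times\Fp$. It wants one \emph{input} and one or two \emph{outputs}.

If $\beta=(a,\xi',q)$, the input is $[a-1,\xi,q(\xi)]$ and the output is $[a,\xi',q(0)+q(1)]$.

If $\beta=(L+1,I)$, the input is $[L,\xi,0]$ and the outputs are $I$ and the prize.

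\item A \emph{start label} is a tuple $(\beta,\chi,I,w)$, where $\beta\in\cB$, $\chi\in\Fp$, $w\in[W]$, and $I$ is a wire item of layer $0$. It wants only $I$.
\end{itemize}
The outputs of a gate label depend only on its slot. Finally, there is one \emph{name item} for every label.

\paragraph{Weak Bidders.} Set
\[
c=4|\cL|/\epsilon^3,\qquad n=c|\cL|,\qquad K=n/\epsilon,\qquad \zeta=\frac{\epsilon}{5nK(L+2)}.
\]
There are $n$ weak bidders. Their types $(\lambda,k,s)$ are independent and uniform in $\cL\times\{0,\dots,K-1\}\times\{0,1\}$. The valuation of such a type is the sum of three parts:
\begin{itemize}
\item $1+\zeta^3(2k+s)$ for the prize;
\item $\zeta$ for each item that $\lambda$ wants;
\item $\zeta^2$ for the name item of $\lambda$.
\end{itemize}
Apart from the $1$, these values total at most $5\zeta$.

\paragraph{Eligible Bidders.} Give each label a \emph{shift} $\Delta\in\Fp^{L+1}$ and a \emph{check} $\chi\in\Fp$. A gate label $(\beta,\xi)$ of layer $a$ has shift $\xi e_a$ and check $\xi^2$. A start label has shift $0$, and its check is its entry $\chi$. For a profile of labels, let
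\[
B=\sum_j\beta_j,\qquad R=-\sum_j\Delta_j,\qquad Q=\sum_j\chi_j.
\]
The \emph{point} of bidder $j$ is $x=R+\Delta_j$. She is \emph{active} if
\[
B-\beta_j=0\qquad\text{and}\qquad Q-\chi_j+x\cdot x=0.
\]
Her point, and whether she is active, depend only on the labels of the others. She is \emph{eligible} if she is active and holds a start label with $I=[0,x_1,g(x)]$. Since a start label has point $R$, the single value $g(R)$ determines who is eligible.

\begin{observation}\label{obs:active}
Fix a profile of labels, and let $a$ be the layer of $B$.
\begin{enumerate}
\item A start label is active if and only if $\beta=B$ and $\chi=Q+R\cdot R$. In particular, exactly $W$ labels are eligible.
\item A gate label is active if and only if $\beta=B$ and $Q+R\cdot R+2R_a\xi=0$. In particular, at most one gate label is active unless $R_a=0$.
\end{enumerate}
\end{observation}

\begin{proof}
Substitute $x=R$ and $x=R+\xi e_a$ in the definition.
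\end{proof}

\subsection{Relating Incentives to Summation}\label{sec:yield}

The \emph{yield} of a mechanism is the probability that it gives the prize to an eligible bidder when the labels are uniform.

\begin{proposition}\label{prop:yes}
If $\Sigma(g)\ne0$, there is a DSIC, IR mechanism for the weak bidders that looks only at their labels, sells the prize only to eligible bidders at price $1$, and has yield at least $1-5\epsilon$. It remains DSIC and IR if the sale of the prize is cancelled by any rule that ignores the entries $k$ and $s$ of the eligible bidders.
\end{proposition}

\begin{proof}
Give every bidder the name item of her reported label with probability $1/n$, for free. Call a bidder \emph{served} if she is active and no label is held by more than $(1+\epsilon)c-1$ of the other bidders. This does not depend on her own report. For a served bidder with point $x$, call $[a,\xi,\sigma]$ \emph{false} if $\sigma\ne g_a(x)$. Assign to her at most one more item:
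\begin{itemize}
\item A gate label is assigned its input if that is false. Otherwise it is assigned its output if that is false. In layer $L+1$ the input is always false, because $\Sigma(g)\ne0$.
\item A start label is assigned $I$ if that is false, and the prize if it is eligible.
\end{itemize}
She receives the assigned item with probability $z=1/\big((W+2)(1+\epsilon)c\big)$. Wire items are free and the prize costs $1$.

\emph{Feasibility.} If anyone is served, every label has at most $(1+\epsilon)c$ holders. So it suffices to show that each item is assigned to at most $W+2$ active labels. By Observation~\ref{obs:active}, at most $W$ of these are start labels. The active gate labels share the slot $B$, of layer $a$ say, and have distinct inputs. It remains to count those that are assigned their common output, which requires $B=(a,\xi',q)$.

If $R_a\ne0$ there is at most one. If $R_a=0$, let $q^*(\xi)=g_{a-1}(R+\xi e_a)$, a polynomial of degree at most two. For the label $(B,\xi)$ we have $g_{a-1}(x)=q^*(\xi)$ and $g_a(x)=q^*(0)+q^*(1)$. So a false output implies $q\ne q^*$, and an input that is not false implies $q(\xi)=q^*(\xi)$. Both hold for at most two values of $\xi$.

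\emph{Incentives.} A bidder who is not served can only lose her name item by lying. Consider a served bidder, and ignore for now her name item and the $\zeta^3$ term. Any report gets her nothing, a false item, or the prize at price $1$. Her utility is thus at most $z\zeta$ if her label wants a false item or the prize, and is $0$ otherwise. Her true label attains this bound, whether or not the sale is cancelled.

It follows that misreporting the label gains at most $2K\zeta^3$, while it loses $\zeta^2/n\ge2K\zeta^3$. Misreporting only $k$ or $s$ does not change what she gets or pays. IR is clear.

\emph{Yield.} The number of holders of a label has mean $c$ and variance at most $c$. By Chebyshev's inequality and a union bound, with probability at least $1-\epsilon$ all these numbers are within $\epsilon c/2$ of $c$. Then every active bidder is served, and the prize is sold with probability at least $W(1-\epsilon)cz\ge1-4\epsilon$.
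\end{proof}

When the sum is zero, the correct sum-check messages close up into a cycle of incentive constraints. Giving the prize to an eligible bidder then forces the mechanism to hand out outputs along this cycle, at profiles where many bidders need the same output.

\begin{proposition}\label{prop:no}
Suppose $\Sigma(g)=0$. Take any DSIC mechanism. Fix the entries $k$ and $s$ of all weak bidders, and the reports of any other bidders. Then the yield is at most $5W(L+1)/p$.
\end{proposition}

\begin{proof}
For $x\in\Fp^{L+1}$, let $q_a$ be $g_{a-1}$ viewed as a polynomial in its $a$-th variable, with the other variables fixed as in $x$. Define slots
\[
\beta^a(x)=(a,x_{a+1},q_a)\quad(a\le L),\qquad \beta^{L+1}(x)=(L+1,[0,x_1,g(x)]).
\]
The slot $\beta^a(x)$ does not depend on $x_a$.

Fix a bidder $j$, and labels for the others that make her active with point $x$. Exactly $|\cB|pW$ labels would make her eligible; let $\lambda^0$ be one of them. For $1\le a\le L+1$, let $\lambda^a$ be the gate label $(\beta^a(x),x_a)$. Its input is $[a-1,x_a,g_{a-1}(x)]$, where for $a=L+1$ we use $\Sigma(g)=0$. So $\lambda^{a-1}$ wants the input of $\lambda^a$. Moreover, $\lambda^{L+1}$ wants both the prize and the one item that $\lambda^0$ wants.

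Let $v^a$ be her vector of item values with label $\lambda^a$, and let $y^a$ be her vector of allocation probabilities when she reports it. Add up the constraints that $\lambda^{a-1}$ does not prefer to report $\lambda^a$, with indices modulo $L+2$. The payments cancel, leaving
\[
\sum_{a=0}^{L+1}y^a\cdot(v^a-v^{a-1})\ge0.
\]
The term $a=0$ is at most $-\zeta y^0_{\rm prize}+\zeta^2$. Each other term is at most $\zeta o^a+\zeta^2$, where $o^a$ is the expected number of outputs of $\lambda^a$ that she receives on reporting $\lambda^a$. Hence
\[
y^0_{\rm prize}\le\sum_{a=1}^{L+1}o^a+(L+2)\zeta.
\]

At a full profile of labels, call a bidder \emph{$a$-correct} if she is active and holds the label $(\beta^a(x),x_a)$ for her point $x$. Let $O_a$ be the total number of their own outputs that the $a$-correct bidders receive. Sum the last inequality over $\lambda^0$, divide by $|\cL|$, average over the others' labels, and sum over $j$. We obtain
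\begin{equation}\label{eq:yield}
\text{yield}\le|\cB|pW\sum_{a=1}^{L+1}\E[O_a]+n(L+2)\zeta.
\end{equation}

All $a$-correct bidders have slot $B$, and hence the same outputs. So $O_a\le2$. If an $a$-correct bidder exists, then $R=x-x_ae_a$, and so
\[
R_a=0,\qquad B=\beta^a(R),\qquad Q=-R\cdot R.
\]
To bound the probability of this event, condition on which bidders hold start labels and on the layers of the gate labels. Except with probability $2e^{-c}\le1/(|\cB|p^2)$, there are both a start label and a gate label of layer $a$. In that case $R_a$ is uniform. Given all the gate labels, which determine $R$, the pair $(B,Q)$ is uniform too. The event therefore has probability at most $2/(|\cB|p^2)$, and $\E[O_a]\le4/(|\cB|p^2)$. Substitute this in~\eqref{eq:yield} and use $n(L+2)\zeta\le1/p$.
\end{proof}

\subsection{Approximation Hardness}\label{sec:strong}

We add a \emph{strong} bidder, who values only the prize, at $h\in\{2,2/\epsilon\}$. Let $r$ be the parity of the bits $s_j$ of the weak bidders who are \emph{not} eligible. If $r=0$ then $h=2$. If $r=1$ then $h=2/\epsilon$ with probability $\epsilon$, and $h=2$ otherwise. Call the resulting prior $\cD_g$.

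\begin{lemma}\label{lem:gap}
Let $p\ge5(L+1)/\epsilon^2$. If $\Sigma(g)\ne0$ then $\OPT\ge5/2-3\epsilon$. If $\Sigma(g)=0$ then $\OPT\le2+3\epsilon$.
\end{lemma}

\begin{proof}
Suppose $\Sigma(g)\ne0$. Offer the prize to the strong bidder at price $2$ if $r=0$, and at price $2/\epsilon$ if $r=1$. This earns $2$ in expectation. Run the mechanism of Proposition~\ref{prop:yes} on the weak bidders, cancelling its sale of the prize if the strong bidder buys. If anyone is served then not all weak bidders are eligible, so $r$ is uniform given the labels. The strong bidder then declines with probability $(1-\epsilon)/2$. The total revenue is at least $2+(1-\epsilon)(1-5\epsilon)/2\ge5/2-3\epsilon$.

Suppose $\Sigma(g)=0$. Take any DSIC, IR mechanism and condition on the labels. Let $\omega$ be the probability that an eligible bidder gets the prize when the strong bidder reports $2$ and all entries $k,s$ are uniform. We claim that the revenue is at most $2+2\epsilon+\omega$. This suffices, since Proposition~\ref{prop:no} shows that $\omega$ is at most $\epsilon$ on average.

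If all weak bidders are eligible, then $h=2$ and the welfare is at most $2+5n\zeta\le2+\epsilon$. Otherwise $r$ is uniform. Let $y_r$ be the probability, given $r$, that a weak bidder gets the prize when the strong bidder reports $2$.

With everything else fixed, bidder $j$'s chance of getting the prize is nondecreasing in $2k_j+s_j$. After averaging over $k_j$, flipping $s_j$ therefore changes this chance by at most $1/K$. If $j$ is not eligible, flipping $s_j$ exchanges the events $r=0$ and $r=1$. The eligible bidders contribute at most $2\omega$ to $y_1$. Thus
\[
y_1\le y_0+n/K+2\omega=y_0+\epsilon+2\omega.
\]

Given $r=0$, the revenue is at most the welfare, which is at most $2(1-y_0)+y_0+\epsilon$. Given $r=1$, both posted prices earn $2$ from the strong bidder, so she pays at most $2$ in expectation. The weak bidders then pay at most $y_1+\epsilon+5n\zeta\le y_1+2\epsilon$. Averaging the two cases gives $2+(y_1-y_0)/2+3\epsilon/2\le2+2\epsilon+\omega$.
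\end{proof}

\begin{lemma}\label{lem:simulate}
A query to $\cD_g$ can be answered, and a sample from $\cD_g$ drawn, with one evaluation of $g$ and $\poly(N)$ further time.
\end{lemma}

\begin{proof}
Sampling needs only $g(R)$. To answer a query, it suffices to find the distribution of $r$ given the types of the weak bidders outside some set $S$. If $S=\emptyset$, this again needs only $g(R)$. Otherwise, $r$ is uniform given the labels unless every bidder in $S$ is eligible.

In that case all bidders in $S$ hold start labels, so the query determines $R$. Their labels have $I=[0,R_1,g(R)]$ and a common pair $(\beta,\chi)$. There are $|\cB|p$ choices of this pair, each of probability $(W/|\cL|)^{|S|}$. For each choice we can check whether the bidders in $S$ are active, and if so compute $r$.
\end{proof}

The next fact is known~\cite{JKRS09,AW09}. We include its short proof.

\begin{lemma}\label{lem:hidden}
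Let $g$ be uniform among polynomials of degree at most two in each variable with $\Sigma(g)=\sigma$. The output distribution of an algorithm that makes fewer than $2^L$ evaluations of $g$ does not depend on $\sigma$.
\end{lemma}

\begin{proof}
Fix fewer than $2^L$ points. By counting dimensions, some nonzero multilinear polynomial vanishes on all of them. It is nonzero at some $z\in\{0,1\}^L$. Multiply it by the multilinear indicator of $z$. The product has degree at most two in each variable, vanishes on the chosen points, and has nonzero sum. Adding a suitable multiple of it is a bijection between any two values of $\sigma$ that preserves the values at these points. So, for fixed coins, each transcript is equally likely under every $\sigma$.
\end{proof}

\begin{theorem}\label{thm:corr}
Fix $\epsilon'>0$. For every $L$ there is an auction with additive bidders, in which $N$ and the number of items are $\poly(L)$, such that the following holds. Every oracle mechanism that makes at most $2^L-2$ queries earns less than $(4/5+\epsilon')\OPT$ on some prior under which all bidders but one are i.i.d.

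If such priors are given by circuits that answer queries, it is \#P-hard under Turing reductions to distinguish $\OPT\le2+\epsilon'$ from $\OPT\ge5/2-\epsilon'$. No polynomial-time DSIC, IR mechanism always earns $(4/5+\epsilon')\OPT$ unless $\mathrm{P}^{\#\mathrm{P}}=\mathrm{BPP}$.
\end{theorem}

\begin{proof}
Take $\epsilon$ small compared to $\epsilon'$, and let $p$ be the least prime that is at least $5(L+1)/\epsilon^2$. Consider the algorithm that samples a profile from $\cD_g$, runs the mechanism, and outputs the total payment. By Lemma~\ref{lem:simulate} it makes fewer than $2^L$ evaluations of $g$. By Lemmas~\ref{lem:gap} and~\ref{lem:hidden}, its expected output is at most $2+3\epsilon$ for a random $g$ with $\Sigma(g)=1$. So this is true for some such $g$, and there $\OPT\ge5/2-3\epsilon$.

For the second part, recall that counting the perfect matchings of a graph is \#P-hard~\cite{Valiant79}. Given a graph with $L$ edges, introduce a variable for each edge and let
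\[
f(x)=\prod_v\;\sum_{e\ni v}x_e\prod_{e'\ni v,\;e'\ne e}(1-x_{e'}).
\]
This polynomial has degree at most two in each variable, and $\Sigma(f)$ is the number of perfect matchings modulo $p$. For $\sigma\in\Fp$, let $g=f-\sigma2^{-L}$. Lemma~\ref{lem:simulate} gives a polynomial-size circuit for $\cD_g$, and by Lemma~\ref{lem:gap} the optimal revenue tells us whether $\Sigma(f)=\sigma$. Trying all $\sigma$, for $L$ suitable primes of polynomial size, determines the count, which is at most $2^L$.

Finally, total payments are bounded by a constant, so the revenue of a polynomial-time mechanism can be estimated by sampling. If the mechanism always earns $(4/5+\epsilon')\OPT$, this estimate separates the two cases of Lemma~\ref{lem:gap}.
\end{proof}

\section{General Objectives}\label{sec:general}

We return to independent bidders and replace revenue by an objective $\obj(t,X)$. As in~\cite{CDW13}, the algorithmic problem takes a profile $t$, a multiplier $c_0\ge0$ and weights on types. It asks for an outcome that maximizes $c_0\obj(t,X)$ plus virtual welfare. A \emph{black-box mechanism} may evaluate $\obj$ and may call an exact algorithm for this problem. It must be DSIC for every objective. For BIC mechanisms, polynomially many calls suffice to come within any inverse-polynomial error of optimality and truthfulness~\cite{CDW13}.

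\begin{theorem}\label{thm:general}
For every $L\ge2$ there is an auction with i.i.d.\ additive bidders, in which $N$ and the number of items are $\poly(L)$, such that the following holds. For every black-box mechanism that makes at most $2^L-2$ calls and evaluations, there is an objective with values in $\{0,1\}$, extended linearly to lotteries, on which the mechanism achieves $O(1/L)$ while some DSIC, IR mechanism achieves at least $1/2$.
\end{theorem}

\begin{proof}
Use only the weak bidders, with $\epsilon=1/10$ and a prime $p\in[L^2,2L^2]$. Let $\obj_g(t,X)$ be $1$ if $X$ gives the prize to a bidder who is eligible at $t$, and $0$ otherwise. Its expectation is the yield. Given $g(R)$, we can evaluate $\obj_g(t,\cdot)$, and we can solve the algorithmic problem one item at a time. So sampling a profile, running the mechanism and evaluating the result takes fewer than $2^L$ evaluations of $g$.

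By Proposition~\ref{prop:no} and Lemma~\ref{lem:hidden}, the mechanism achieves at most $50(L+1)/p$ for some $g$ with $\Sigma(g)=1$. For this $g$, Proposition~\ref{prop:yes} gives a mechanism that achieves at least $1/2$.
\end{proof}

\appendix
\section{Omitted Proofs from Sections~\ref{sec:prelim} and~\ref{sec:revenue}}\label{app:routine}

\begin{proof}[Proof of Lemma~\ref{lem:spanner}]
We follow~\cite{AK08,KKL09}. Fix $i$ and let $v(X)=(s(X))_{s\in T_i}$. For any $w$, calling $G$ on $w$ and on $-w$ finds an outcome with $|w\cdot v(X)|\ge\alpha\max_{X'}|w\cdot v(X')|$.

Start with an empty list of outcomes. Make these calls for each $w$ in a basis of the orthogonal complement of the listed value vectors. If some call gives $w\cdot v(X)\ne0$, add $X$ to the list and repeat. When we stop, the list gives a basis for the span of $v(\cF)$.

Next, make the calls for each coefficient functional of this basis. If an outcome is found with a coefficient of absolute value more than $2$, swap it for the corresponding list element and repeat. A swap more than doubles the volume spanned by the basis. The squared volume is a nonzero rational of bit complexity $\poly(N,b)$, so there are only $\poly(N,b)$ swaps. At the end, all coefficients of all outcomes are at most $2/\alpha$ in absolute value. Finally, replace each listed outcome $X$ by $X^{\{i\}}$.
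\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Computing $\hat V$ is a convex quadratic program of polynomial size, which can be solved exactly in polynomial time~\cite{KTK80}. If $\|\hat V-V\|>\delta$, reject with $g=(\hat V-V)/\|\hat V-V\|^2$. Every tuple $U$ of truthful menus satisfies $(\hat V-V)\cdot(U-\hat V)\ge0$, so $g\cdot(U-V)\ge1$.

Otherwise let $y=Y_t(V)$, so that $\|y\|^2\le N(C+1)^2$. Start with $Z$ equal to the null outcome, let $\nu=\delta^2/(8NC^2)$, and repeat the following.
\begin{enumerate}
\item Let $w=y-\pi(Z)$. If $\|w\|\le\delta$, accept.
\item Use $G$ to find $X$ with $w\cdot\pi(X)\ge\max_{z\in\alpha P}w\cdot z$.
\item If $w\cdot(y-\pi(X))\ge\|w\|^2/2$, reject. The vector $g$ equals $-w/\|w\|^2$ on the coordinates read by $Y_t$, and is zero elsewhere.
\item Otherwise replace $Z$ by the mixture $(1-\nu)Z+\nu X$.
\end{enumerate}
If we reject in step~3, then $\|g\|\le1/\delta$, and every admissible $U$ satisfies
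\[
g\cdot(U-V)=\frac{w\cdot(y-Y_t(U))}{\|w\|^2}\ge\frac{w\cdot(y-\pi(X))}{\|w\|^2}\ge\frac12.
\]
If we reach step~4, then $w\cdot(\pi(X)-\pi(Z))>\|w\|^2/2>\delta^2/2$, while $\|\pi(X)-\pi(Z)\|^2\le4NC^2$. So $\|w\|^2$ drops by at least $\nu\delta^2-4NC^2\nu^2=\nu\delta^2/2$. There are therefore $\poly(M)$ iterations. The lottery $Z$ is supported on $\poly(M)$ outcomes, and its probabilities have polynomial bit complexity.
\end{proof}

\end{document}
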